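\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Oi}{\mathcal O}
\newcommand{\Ei}{\mathcal E}
\newcommand{\Wi}{\mathcal W}
\newcommand{\Gi}{\mathcal G}
\newcommand{\Li}{\mathcal L}
\newcommand{\Ti}{\mathcal T}
\newcommand{\Bi}{\mathcal B}
\newcommand{\Fi}{\mathcal F}
\newcommand{\sB}{\mathsf B}
\newcommand{\sd}{\mathsf d}
\newcommand{\rng}{S_{[0,N]}}
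\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1.}\ }

\begin{document}

\title{Polylogarithmic fluctuations of the random walk range\\ conditioned on survival among Bernoulli obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a simple random walk on $\Z^d$, $d\ge2$, conditioned under the annealed law to avoid Bernoulli obstacles up to time $N$. Its range is known to be a ball of radius $\varrho_N\asymp N^{1/(d+2)}$ up to an error $\varrho_N^\epsilon$ for some $\epsilon<1$, and to have at most $\varrho_N^{d-1}(\log\varrho_N)^a$ boundary sites for some $a>0$. We reduce the error to $C(\log N)^2$ and show that it cannot be reduced below $c\log N$. We also prove that the size of the boundary is of exact order $\varrho_N^{d-1}$.
\end{abstract}

\noindent{\it MSC 2020.} Primary: 60K37; Secondary: 60K35, 35R35.

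\noindent{\it Keywords.} Bernoulli obstacles, random walk range, annealed law, free boundary, fluctuations.

\tableofcontents

\section{Introduction}

Fix $d\ge2$ and $p\in(0,1)$, and put $\beta:=\log(1/p)$. Each site of $\Z^d$ is independently open with probability $p$, and otherwise carries an obstacle. We write $\Oi$ for the set of obstacles and $\P,\E$ for its law and expectation. Let $(S_n)_{n\ge0}$ be an independent simple random walk, with law $\bP_x$ when started at $x$, and $\bP:=\bP_0$. Let $\tau_\Oi$ be its hitting time of $\Oi$. Our subject is the range $\rng:=\{S_0,\dots,S_N\}$ under the \emph{annealed law}
\[
\mu_N:=\P\otimes\bP(\,\cdot\mid\tau_\Oi>N),\qquad Z_N:=\P\otimes\bP(\tau_\Oi>N)=\bE\big[p^{|\rng|}\big].
\]
Under $\mu_N$, a path has weight proportional to $p^{|\rng|}$. Given the path, the sites outside its range are still independently open with probability $p$.

We first recall what is known. Let $\lambda_*$ be the principal Dirichlet eigenvalue of the continuum Laplacian $-\Delta_c$ in the ball of radius one, and let $\omega_d$ be the volume of that ball. Donsker and Varadhan~\cite{DV79} proved that $-\log Z_N$ is asymptotic to the minimum over $r$ of $\beta\omega_dr^d+N\lambda_*/(2dr^2)$. The minimum is attained at
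\[
\varrho_N:=\Big(\frac{\lambda_*N}{d^2\beta\omega_d}\Big)^{1/(d+2)}.
\]
Confinement to a ball of about this radius was proved by Sznitman~\cite{S91} and Bolthausen~\cite{B94} for $d=2$, and by Povel~\cite{P99} for $d\ge3$; the papers \cite{S91,P99} treat the continuum model. That the walk also covers the ball is due to Bolthausen for $d=2$. In general dimension it is due to Ding, Fukushima, Sun and Xu~\cite{DFSX} and, independently, to Berestycki and Cerf~\cite{BC}; see also~\cite{DFSXb}. We use these results in the form given in~\cite{DFSX}, writing $B(x;r)$ for the open Euclidean ball or for its lattice points.

\begin{thmx}[Confinement and covering]\label{th:A}
There are $\epsilon\in(0,1)$ and $x_N=x_N(\Oi)\in B(0;\varrho_N)\cap\Z^d$ such that
\[
\lim_{N\to\infty}\mu_N\big(B(x_N;\varrho_N-\varrho_N^\epsilon)\subset\rng\subset B(x_N;\varrho_N+\varrho_N^\epsilon)\big)=1 .
\]
\end{thmx}

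The authors of~\cite{DFSX} raise the question of the true scale of the fluctuations. To our knowledge, an unspecified power $\varrho_N^\epsilon$ has remained the best bound. Our first main result shows that the scale is polylogarithmic.

\begin{theorem}[Fluctuations, upper bound]\label{th:upper}
Let $d\ge2$ and $p\in(0,1)$. There are $C<\infty$ and $z_N=z_N(\Oi)\in\Z^d$ such that
\[
\lim_{N\to\infty}\mu_N\Big(B\big(z_N;\varrho_N-C(\log N)^2\big)\subset\rng\subset B\big(z_N;\varrho_N+C(\log N)^2\big)\Big)=1 .
\]
\end{theorem}

This can be improved by at most one factor of $\log N$, whatever center and radius are used.

\begin{theorem}[Fluctuations, lower bound]\label{th:lower}
Let $d\ge2$ and $p\in(0,1)$. There is $c>0$ such that
\[
\lim_{N\to\infty}\mu_N\big(B(y;a)\subset\rng\subset B(y;a+c\log N)\text{ for some }y\in\R^d,\ a>0\big)=0 .
\]
\end{theorem}

Our other main result concerns the external boundary $\partial A$ of a set $A\subset\Z^d$, that is, the sites outside $A$ with a neighbor in $A$. It is proved in~\cite{DFSX} that $|\partial\rng|\le\varrho_N^{d-1}(\log\varrho_N)^a$ with high probability, for some $a>0$. We remove the logarithmic factor.

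\begin{theorem}[Boundary size]\label{th:boundary}
Let $d\ge2$ and $p\in(0,1)$. There are $c,C\in(0,\infty)$ such that
\[
\lim_{N\to\infty}\mu_N\big(c\varrho_N^{d-1}\le|\partial\rng|\le C\varrho_N^{d-1}\big)=1 .
\]
\end{theorem}

\begin{remark}
We do not determine the exact order of the fluctuations between $\log N$ and $(\log N)^2$. The square may be genuine. For small $p$, one expects the boundary near the coordinate axes to consist of flat terraces, separated by steps of logarithmically large energy. A formal calculation then suggests that the ball is flattened there by an amount of order $(\log N)^2$. We have no proof of this.
\end{remark}

We now indicate the work on which our method draws. Switching the environment is the main tool of~\cite{DFSX}, and the comparison of $Z_N$ with the moments of a random eigenvalue appears in~\cite{P99}. We view the principal eigenfunction as an almost minimizer of the one-phase functional of Alt and Caffarelli~\cite{AC}, and we adapt their proofs of Lipschitz continuity and non-degeneracy. Improvement of flatness by linearization, and comparison of almost minimizers with barriers, follow De Silva~\cite{DS} and De Silva and Savin~\cite{DSS}. Large-scale versions in periodic media are due to Feldman~\cite{F}.

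Energy comparisons of this kind lose a term of surface order, so they cannot see fluctuations below $\varrho_N^{1/2}$. The same scale appears, for the symmetric difference, in the work of Cicalese, Kreutz, Leonardi and Morselli~\cite{CKLM} on lattice Faber--Krahn minimizers. We get past it by shifting columns of obstacles, in the spirit of Dobrushin's interface shifts~\cite{D}. This provides a lattice substitute for domain variations.

Below, $\varrho:=\varrho_N$ and $N$ is large. The constants $c,C$ depend only on $d$ and $p$ and may change at each occurrence. A list of notation is in Appendix~\ref{app}.

\section{Proof Outline}

In this section we reduce Theorem~\ref{th:upper} to an estimate on an eigenfunction, set up the switching argument, and state the two propositions from which the estimate follows.

\subsection{Reduction to the Principal Eigenfunction}

The walk stays in $\Lambda:=[-N,N]^d\cap\Z^d$ up to time $N$, so we add all sites outside $\Lambda$ to $\Oi$. We write $\nabla f$ for the increment of $f$ along an edge, and $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the product and norm of $\ell^2(\Z^d)$. Put
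\[
\Delta f(x):=\sum_{y\sim x}(f(y)-f(x)),\qquad \Ei(f,g):=\sum_{\rm edges}\nabla f\,\nabla g,\qquad \Ei(f):=\Ei(f,f).
\]
Continuum derivatives are denoted by $\partial$.

Let $\lambda=\lambda(\Oi)$ be the minimum of $\Ei(f)/\|f\|^2$ over $f$ vanishing on $\Oi$, with $\lambda:=2d$ if no site is open. Let $u\ge0$ be a minimizer with
\[
\|u\|^2=N/(2d\beta).
\]
The transition matrix $P$ of the killed walk has norm $\kappa:=1-\lambda/(2d)$, and $Pu=\kappa u$. Put $\Wi(\Oi):=\kappa^N$. Since $0\le u/\|u\|\le1$, we have $\Wi\le\sum_{x\in\Lambda}\bP_x(\tau_\Oi>N)$. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:ZW}
\E[\Wi]\le|\Lambda|Z_N,\qquad \bP(\tau_\Oi>N)\le|\Lambda|^{1/2}\Wi .
\end{equation}

Define
\[
L:=\Delta+\lambda,\qquad \sigma:=Lu,\qquad Q(f,g):=\Ei(f,g)-\lambda\ip fg,\qquad Q(f):=Q(f,f).
\]
The \emph{flux} $\sigma$ vanishes at open sites and equals $\sum_{y\sim x}u(y)$ at $x\in\Oi$. In particular, $\sigma u=0$ and $Q(u)=0$. We will often use the identities
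\begin{equation}\label{eq:IMS}
Q(u,f)=-\ip\sigma f,\qquad Q(\zeta f)=\sum_{{\rm edges}\ \{x,y\}}f(x)f(y)(\zeta(x)-\zeta(y))^2-\ip{\zeta^2f}{Lf}.
\end{equation}

Let $U_1$ be the radial solution of $\Delta_cU_1+\lambda_*U_1=0$ on $\R^d$ with outward normal derivative $-1$ on the unit sphere, and let $U_a(x):=aU_1(x/a)$. By Rellich's identity,
\begin{equation}\label{eq:norm}
\int_{B(0;a)}U_a^2=\frac{d\omega_d}{2\lambda_*}\,a^{d+2},\qquad\text{which equals $\|u\|^2$ when }a=\varrho .
\end{equation}
Let $R$ be an integer nearest to $(\lambda_*/\lambda)^{1/2}$, and let $z=z_N$ be a lattice point nearest to the barycenter of $u^2$. Put
\[
\sB:=B(z;R),\qquad U:=U_R(\cdot-z),\qquad \bar U:=U1_{\sB},\qquad \lambda_R:=\lambda_*/R^2,\qquad \iota:=N^{-10d}.
\]
Then $|\lambda-\lambda_R|\le CR^{-3}$, so that $LU=O(R^{-2})$ on $B(z;2R)$. Theorem~\ref{th:upper} will follow from its analogue for $u$.

\begin{theorem}\label{th:u}
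With $\mu_N$-probability tending to one,
\[
\|u-\bar U\|_\infty+|R-\varrho|\le C(\log N)^2,\qquad u\le\iota\ \text{ outside }B\big(z;R+C(\log N)^2\big).
\]
\end{theorem}

\subsection{Environment Switching}

\begin{definition}
A \emph{move} is a triple $(E,T,m)$, where $E$ is a set of obstacle configurations, $T$ is a map on configurations and $|m|\le C\varrho^d$, such that
\[
\E[\Wi(T\Oi)1_E]\le p^m\,\E[\Wi].
\]
\end{definition}

For example, suppose that $E$ depends only on the sites of a set $W\subset\Lambda$ and that $\P(E)\le p^n$. \emph{Closing} all sites of $W$ is then a move with $m=n$, because $\Wi$ is decreasing in $\Oi$. \emph{Opening} them is a move with $m=n-|W|$.

\begin{lemma}[Switching]\label{lem:switch}
Fix a deterministic family of $N^{O(1)}$ moves. Outside an event of $\mu_N$-probability at most $1/N$, the following holds whenever $\lambda\le C\varrho^{-2}$. If $(E,T,m)$ is in the family, $\Oi\in E$, and $v\colon\Lambda\to[0,N]$ satisfies $\|v\|\le C\|u\|$ and $v\le\iota$ on $T\Oi$, then
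\begin{equation}\label{eq:switch}
Q(v)\ge m-C\log N-C|m|\Big(\Big|\frac{\|v\|^2}{\|u\|^2}-1\Big|+\varrho^{-2}\Big).
\end{equation}
\end{lemma}

\pf{Lemma~\ref{lem:switch}}
By~\eqref{eq:ZW}, the event $E\cap\{\Wi(T\Oi)>N^bp^m\Wi(\Oi)\}$ has $\mu_N$-probability at most $|\Lambda|^{3/2}N^{-b}$. Take $b$ large and apply a union bound. We may then assume that $\Wi(T\Oi)\le p^{m'}\Wi(\Oi)$, where $m':=m-C\log N$. Taking $N$-th roots gives
\[
\lambda(T\Oi)-\lambda\ge(2d-\lambda)(1-e^{-\beta m'/N})=m'\|u\|^{-2}(1+O(\varrho^{-2})).
\]
Setting $v$ to zero on $T\Oi$ changes $Q(v)$ and $\|v\|^2$ by at most one. After this change, $Q(v)\ge(\lambda(T\Oi)-\lambda)\|v\|^2$, and~\eqref{eq:switch} follows. \qed

\medskip
Every move used below is determined by boundedly many integers of size $N^{O(1)}$, such as $R$, the coordinates of $z$, a radius and a center. Radii and centers are rounded where necessary. We let the moves range over all values of these integers, which gives finitely many deterministic families.

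Let $\Gi$ be the set of obstacle configurations for which
\begin{enumerate}
\item[(G1)] $B(x_N;\varrho-\varrho^\epsilon)$ contains no obstacle;
\item[(G2)] obstacles occupy at least a fraction $(1-p)/2$ of $B(x;\log N)$ whenever $|x-x_N|\ge\varrho+2\varrho^\epsilon$;
\item[(G3)] the conclusion of Lemma~\ref{lem:switch} holds for each of these families.
\end{enumerate}
Then $\mu_N(\Gi)\to1$. For (G2) this follows from Theorem~\ref{th:A}, the independence of the sites outside the range, and $(\log N)^d\gg\log N$. Sections~\ref{S:apriori}--\ref{S:shift} are deterministic: they concern a fixed $\Oi\in\Gi$, and all estimates are uniform over $\Gi$.

\subsection{Proof Outline for the Eigenfunction Estimate}

Let $K$ be a large constant, and put
\[
s:=\Big\lceil\max\big\{\|u-\bar U\|_\infty,\ K^2(\log N)^2\big\}\Big\rceil,\qquad t:=\sqrt s\ge K\log N .
\]
Constants $c,C$ do not depend on $K$, whereas $c_K,C_K$ and $o(\cdot)$ may. Lemma~\ref{lem:first} will show that $s=o(\varrho)$. We improve the bound $\|u-\bar U\|_\infty\le s$ in two steps.

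\begin{proposition}[Interior]\label{prop:int}
If $K$ is large enough, then $|u-U|\le s/20$ at all sites with $|x-z|\le R-Ks$.
\end{proposition}

\begin{proposition}[Boundary layer]\label{prop:bdry}
If $K$ is large enough and the conclusion of Proposition~\ref{prop:int} holds, then $\|u-\bar U\|_\infty\le s/2$.
\end{proposition}

\pf{Theorem~\ref{th:u}}
The two propositions force $s=\lceil K^2(\log N)^2\rceil$. The bound outside the ball is then Lemma~\ref{lem:layer}. Moreover, $\|u\|^2=\int\bar U^2+O(sR^{d+1})$, so~\eqref{eq:norm} gives $|R-\varrho|\le Cs$. \qed

\medskip
Proposition~\ref{prop:bdry} is proved by comparison with barriers. The main step is Proposition~\ref{prop:int}, for which we show that the flux $\sigma$ is very evenly spread over the sphere.

The idea is to shift a patch of the boundary layer, of diameter $r$, by one lattice unit. This preserves all the randomness inside the patch, so there is no cost of order $r^{d-1}$. There is a cost only along the rim of the patch, and it is $O(r^{d-2}\log N)$. After linearization around $U$, each dyadic scale $r\ge Ks$ contributes $O(t+s^2/r)$ to $u-U$. These contributions sum to $O(t\log N+s/K)=O(s/K)$.

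Theorems~\ref{th:lower} and~\ref{th:boundary} have short separate proofs. The second rests on the fact that the total flux is $O(\varrho^{d-1})$.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{S:apriori} collects a priori estimates on $u$. Section~\ref{S:barrier} proves Proposition~\ref{prop:bdry}, together with an energy bound that is needed in Section~\ref{S:shift} to prove Proposition~\ref{prop:int}. The three main theorems are proved in Section~\ref{S:main}.

\section{A Priori Estimates on the Eigenfunction}\label{S:apriori}

\subsection{Lipschitz Bound and First Approximation}

We use the standard heat kernel, Green function, Harnack and gradient estimates for simple random walk in a ball; see~\cite[Chapter 6]{LL}.

By (G1), $\lambda\le(1+o(1))\lambda_*\varrho^{-2}$. Writing $u=\kappa^{-n}P^nu$ with $n=\lceil\varrho^2\rceil$ and using the Cauchy--Schwarz inequality, we get
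\[
u\le C\varrho^{-d/2}\|u\|\le C\varrho .
\]

Suppose that $C\le\ell\le c\varrho$ and that obstacles occupy at least a fraction $(1-p)/2$ of $B(x;\ell)$. The walk from $x$ then hits $\Oi$ before leaving $B(x;2\ell)$ with probability at least $c$, and its mean exit time is $O(\ell^2)$. Since $\Delta u=-\lambda u$ at open sites, optional stopping gives
\begin{equation}\label{eq:hit}
u(x)\le(1-c)\max_{B(x;3\ell)}u .
\end{equation}
By (G2), we can iterate this $C\log N$ times with $\ell=\log N$. Hence
\begin{equation}\label{eq:far}
u\le\iota\quad\text{outside }B(x_N;\varrho+3\varrho^\epsilon).
\end{equation}

Let $\sd(x):=\operatorname{dist}(x,\Oi)$.

\begin{lemma}[Flux and Lipschitz bounds]\label{lem:lip}
For $x,y\in\Z^d$ and $1\le r\le10\varrho$,
\begin{align}
\sigma(B(x;r))&\le Cr^{d-1}+Cr^{d/2-1}\sqrt{\log N},\label{eq:flux}\\
|u(x)-u(y)|&\le C(|x-y|+\log N).\label{eq:lip}
\end{align}
In particular, $u\le C(\sd+\log N)$.
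\end{lemma}

\pf{Lemma~\ref{lem:lip}}
By~\eqref{eq:far}, it suffices to consider points at distance $O(\varrho)$ from the origin. Open $B(x;2r)$, and take $v=u+a\zeta$. Here $a:=r+r^{1-d/2}\sqrt{\log N}$, and $\zeta$ is a cutoff equal to one on $B(x;r)$ and supported in $B(x;2r)$. By~\eqref{eq:IMS} and~\eqref{eq:switch},
\[
-2a\,\sigma(B(x;r))+Ca^2r^{d-2}\ge Q(v)\ge-C(r^d+\log N).
\]
Since $r^d+\log N\le Ca^2r^{d-2}$, this gives~\eqref{eq:flux}.

Next let $x_0\in\Oi$ and $1\le r\le\varrho$. Let $G$ be the Green function of $-\Delta$ in $B(x_0;2r)$, and let $H$ be the harmonic function in that ball with the boundary values of $u$. Then $u=H-G\sigma+\lambda Gu$. Since $u(x_0)=0$, the bound~\eqref{eq:flux} gives
\[
H(x_0)\le G\sigma(x_0)\le C\sum_{1\le2^k\le4r}2^{k(2-d)}\sigma(B(x_0;2^k))\le Cr+C\sqrt{\log N}\log(2r)\le C(r+\log N).
\]
Also $\lambda Gu\le Cr^2/\varrho\le Cr$. By Harnack's inequality, $u\le C(r+\log N)$ on $B(x_0;r)$. Together with $u\le C\varrho$, this proves $u\le C(\sd+\log N)$.

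This bound implies~\eqref{eq:lip} when $\sd(x)\le2|x-y|+\log N$. Otherwise we use the interior gradient estimate. It shows that the increments of $u$ are bounded by $C$ wherever $\sd\ge\frac14\log N$, and we sum them along a path from $x$ to $y$. \qed

\begin{lemma}\label{lem:first}
We have $R/\varrho\to1$, $|z-x_N|=o(\varrho)$ and $\|u-\bar U\|_\infty=o(\varrho)$.
\end{lemma}

\pf{Lemma~\ref{lem:first}}
Take any sequence of configurations in $\Gi$. The multilinear interpolations of $\varrho^{-1}u(x_N+\varrho\,\cdot)$ are bounded in $H^1(\R^d)$. By~\eqref{eq:lip} and~\eqref{eq:far}, a subsequence converges uniformly and in $L^2$ to some $f\ge0$ in $H^1_0(B(0;1))$.

By~\eqref{eq:norm}, $f$ has the same norm as $U_1$ on the unit ball. Its Rayleigh quotient is at most $\liminf\varrho^2\lambda\le\lambda_*$. Hence $f=U_1$ on the unit ball and $\varrho^2\lambda\to\lambda_*$. The three assertions follow. \qed

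\subsection{The Boundary Layer}

From now until the end of Section~\ref{S:shift}, we translate coordinates so that $z=0$.

Fix a small $\delta>0$ such that the radial derivative of $U$ lies in $[-2,-1/2]$ on the annulus $\big||x|-R\big|\le10\delta R$. A \emph{window} is a ball $B(x_0;r)$ with $\big||x_0|-R\big|\le d$ and $Ks\le r\le\delta R$. We write $|\nabla f|(x)$ for the largest absolute increment of $f$ over the edges contained in $B(x;3)$. By~\eqref{eq:lip}, $|\nabla u|\le C\log N\le Ct/K$.

\begin{lemma}\label{lem:layer}
There is $C_0$ such that $u(x)\ge2s$ if $|x|\le R-C_0s$, and $u(x)\le\iota$ if $|x|\ge R+C_0s$.
\end{lemma}

\pf{Lemma~\ref{lem:layer}}
The first assertion follows from $u\ge\bar U-s$.

For the second, let $c_1$ be small and $\sqrt{\log N}/c_1\le\ell=o(\varrho)$. Suppose that $|x|\le2R$ and that $u\le c_1\ell$ on $B(x;3\ell)$. We claim that obstacles occupy at least a fraction $(1-p)/2$ of $B(x;\ell)$.

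The opposite event has $\P$-probability at most $p^{c\ell^d}$. If it occurs, close $B(x;\ell)$ and take $v=(1-\zeta)u$, where $\zeta$ is a cutoff equal to one on $B(x;\ell)$ and supported in $B(x;2\ell)$. Then~\eqref{eq:IMS} and~\eqref{eq:switch} give
\[
Cc_1^2\ell^d\ge Q(v)\ge c\ell^d-C\log N\ge(c-Cc_1^2)\ell^d,
\]
which is false for small $c_1$. This proves the claim.

Now suppose that $u\le M\le s$ outside $B(0;R+a)$, and put $\ell:=\lceil\max\{M,\sqrt{\log N}\}/c_1\rceil$. By the claim, \eqref{eq:hit} and~\eqref{eq:far}, we have $u\le\max\{(1-c)M,\iota\}$ outside $B(0;R+a+3\ell)$. Start from $a=0$ and $M=s$. After $C\log N$ steps we reach the bound $\iota$, and the radius has grown by at most $Cs+C(\log N)^{3/2}\le Cs$. \qed

\medskip
We call $\Li:=\{x\colon\big||x|-R\big|\le2C_0s\}$ the \emph{layer}. Lemma~\ref{lem:layer} shows that, with $C_1:=2C_0+1$,
\begin{equation}\label{eq:trap}
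U-s\le u\le(U+C_1s)_++\iota\qquad\text{if }\big||x|-R\big|\le10\delta R .
\end{equation}
Outside $\Li$ we have $\sigma\le2d\iota$. Such values contribute $O(1)$ to all the sums below.

\begin{lemma}\label{lem:energy}
For every window $B=B(x_0;r)$ and every $a\ge\log N$,
\[
\sum_B|\nabla u|^2\le Cr^d,\qquad \sum_{B\cap\{u\le a\}}|\nabla u|^2\le Car^{d-1},\qquad \sum_B\frac{|\nabla u|^2}{1+\sd}\le Cr^{d-1}\log N .
\]
\end{lemma}

\pf{Lemma~\ref{lem:energy}}
We have $u\le Cr$ on $B(x_0;8r)$. Applying~\eqref{eq:IMS} with $f=u$ and a cutoff at scale $r$ gives the first bound, even on $B(x_0;4r)$.

Let $\zeta$ be a cutoff equal to one on $B(x_0;2r)$ and supported in $B(x_0;3r)$. The function $\zeta\,(u\wedge a)$ vanishes on $\Oi$, so $Q(u,\zeta\,(u\wedge a))=0$. Expanding this identity, we get
\[
\sum_{\text{edges in }B(x_0;2r)}\nabla u\,\nabla(u\wedge a)\le\frac{Ca}r\sum_{B(x_0;4r)}|\nabla u|+C\lambda ar^{d+1}\le Car^{d-1}.
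\]
If $u(x)\le a$, then $u\le Ca$ on $B(x;3)$. So the second bound follows on replacing $a$ by $Ca$.

For the third bound, use $u\le C(\sd+\log N)$ and the second bound. The set $\{\sd\le\log N\}$ contributes at most $Cr^{d-1}\log N$. Each of the $O(\log N)$ larger dyadic ranges of $\sd$ contributes at most $Cr^{d-1}$. \qed

\section{Comparison with Barriers}\label{S:barrier}

\subsection{The Comparison Lemma}

Let $B(x_0;r)$ be a window, and let $W$ be the set of lattice points in a convex subset of it. A \emph{barrier} is a function $V=U+\zeta$ with $|\partial^k\zeta|\le Csr^{-k}$ on $B(x_0;2r)$ for $k\le2$. As $K$ is large, $\{V=0\}$ is a Lipschitz graph at distance $O(s)$ from $\partial\sB$. Thus $O(r^{d-1})$ edges leave $W$ or cross $\{V=0\}$ in $W$, and $O(tr^{d-1})$ sites of $W$ have $|V|\le t$.

Put $\Err:=r^{d-1}(t+s^2/R)$. The next lemma is used for two explicit polynomial families of pairs $(W,V)$.

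\begin{lemma}\label{lem:barrier}
{\rm(i)} Suppose that $u\le V_++\iota$ on $\partial W$. Put
\[
f:=(u-V_+-\iota-t)_+1_W,\qquad A:=W\cap\{V\le0,\ u>t/2\}.
\]
Then
\begin{equation}\label{eq:B+}
\sum_{\text{\rm edges in }\{f>0\}}(\nabla(u-V))^2+\sum_A(1-|\partial V|^2)-2\ip{\lambda u+\Delta V}f\le C\,\Err .
\end{equation}
{\rm(ii)} Suppose that $V\le u$ on $\partial W$ and that $|\partial V|^2\ge1+c/K$ on $W$. Then
\begin{equation}\label{eq:B-}
\sum_W(V-u)_+\,\Delta V\le C_K\,\Err .
\end{equation}
\end{lemma}

\pf{Lemma~\ref{lem:barrier}}
We begin with an entropy bound. By Lemma~\ref{lem:lip}, $\sd\ge ct$ on $\{u>t/2\}$. Tile $\Z^d$ by cubes of side $\lceil c't\rceil$, with $c'$ so small that every cube meeting $\{u>t/2\}$ is free of obstacles.

Let $W'\subset W$ be a deterministic set at distance $O(s)$ from $\partial\sB$. It meets at most $Csr^{d-1}t^{-d}\le Cr^{d-1}$ cubes. Let $E_n$ be the event that at least $n$ sites of $W'$ lie in cubes whose intersection with $W'$ is open. A union bound over the sets of such cubes gives
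\[
\P(E_n)\le p^{\,n-Cr^{d-1}}.
\]
The event $E_n$ occurs for $n=|W'\cap\{u>t/2\}|$.

In both parts below, $|v-u|\le Cs$ by~\eqref{eq:trap}, so that $\|v\|^2/\|u\|^2=1+O(s/R)$. Also $|m|\le Csr^{d-1}$. The error in~\eqref{eq:switch} is therefore $O(\Err)$.

\smallskip\noindent\underline{Part (i)}:
Close $W':=W\cap\{V\le0,\ |x|\le R+C_0s\}$ on the event $E_{|A|}$. Take $v=u-b$, where $b:=(u-V_+-\iota)_+1_W$. Since $b$ vanishes on $\Oi$, we have $Q(v)=Q(b)$. Hence
\begin{equation}\label{eq:closeA}
\Ei(b)\ge Q(b)\ge|A|-C\,\Err .
\end{equation}

Put $I(g):=\ip{\lambda u+\Delta V_+}g$. For $g=b$ and for $g=f$, the boundary assumption gives $(\nabla g)^2\le\nabla(u-V_+)\nabla g$ on every edge. Summing over edges, we obtain $\Ei(g)\le I(g)$. Moreover, $0\le b-f\le t$ and $\sum_W|\lambda u+\Delta V_+|\le Cr^{d-1}$. Therefore
\[
\Ei(b)\le I(b)\le I(f)+C\,\Err\le2I(f)-\Ei(f)+C\,\Err .
\]
Writing $V_+=V+V_-$ and using~\eqref{eq:closeA}, we get
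\[
\Ei(f)+2\Ei(V_-,f)+|A|-2\ip{\lambda u+\Delta V}f\le C\,\Err .
\]

The first two terms equal the sum of $(\nabla(f+V_-))^2-(\nabla V_-)^2$ over the edges that meet $\{f>0\}$. On an edge inside $\{f>0\}$, we have $\nabla(f+V_-)=\nabla(u-V)$. Apart from $O(r^{d-1})$ exceptions, an edge that meets $\{f>0\}$ and has $\nabla V_-\ne0$ lies in $W\cap\{V\le0\}$. Both its endpoints are then in $A$, because $|\nabla u|<t/2$. So the sum of $(\nabla V_-)^2$ is at most $\sum_A|\partial V|^2+Cr^{d-1}$, and~\eqref{eq:B+} follows.

\smallskip\noindent\underline{Part (ii)}:
Put $W':=W\cap\{V>0,\ |x|\ge R-C_0s\}$ and $A':=W'\cap\{u\le t/2\}$. Open $W'$ on the event $E_{|W'|-|A'|}$. Take $v=u+b$, where $b:=(V-u)_+1_W$. This gives
\[
Q(v)\ge-|A'|-C\,\Err .
\]
As before, $\Ei(b)\le\Ei(V-u,b)$, and hence
\[
Q(v)\le\Ei(b)+2\Ei(u,b)\le-2\ip{\Delta V}b-\Ei(b).
\]

Let $x\in A'$ with $V(x)>t$. Then $V>u$ at $x$ and at its neighbors. These neighbors therefore lie in $W$, and $b=V-u$ at all these sites. By the assumption on $\partial V$ and Young's inequality,
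\[
\sum_{i=1}^d(b(x+e_i)-b(x))^2\ge1-CK|\nabla u|(x)^2 .
\]
Summing over $x$ and using Lemma~\ref{lem:energy}, we get $\Ei(b)\ge|A'|-C_Ktr^{d-1}$. This proves~\eqref{eq:B-}. \qed

\medskip
The first consequence is the energy bound needed in Section~\ref{S:shift}.

\begin{lemma}\label{lem:cacc}
For every window $B(x_0;r)$,
\[
\sum_{B(x_0;r/3)\cap\{u>3t\}}|\nabla(u-U)|^2\le C(tr^{d-1}+s^2r^{d-2}).
\]
\end{lemma}

\pf{Lemma~\ref{lem:cacc}}
Take $W=B(x_0;r)$. Choose $\zeta$ equal to $-2s$ on $B(x_0;r/2)$ and to $C_1s$ outside $B(x_0;3r/4)$. By~\eqref{eq:trap}, Lemma~\ref{lem:barrier}(i) applies.

We have $|A|\le Csr^{d-1}$, and $1-|\partial V|^2=O(s/r)$ on $A$. On $\{f>0\}$ we have $f\le Cs$ and
\[
\lambda u+\Delta V=LU+\lambda(u-U)+\Delta\zeta=O(s/r^2).
\]
So the first sum in~\eqref{eq:B+} is at most $C(tr^{d-1}+s^2r^{d-2})$. Finally, in $B(x_0;r/2)$ we have $u-V\ge s$, so $f>0$ wherever $u>2t$. This includes $B(x;3)$ whenever $x\in B(x_0;r/3)$ and $u(x)>3t$. \qed

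\subsection{Proof of Proposition~\ref{prop:bdry}}

By the hypothesis and Lemma~\ref{lem:layer}, we need only consider a site $x$ with $\big||x|-R\big|\le Ks$. Let $x_0$ be a lattice point nearest to $Rx/|x|$, and let $\nu:=-x_0/|x_0|$. Use coordinates $(y',y_\nu)$ in which a general point is $x_0+2Ks(y'+y_\nu\nu)$ with $y'\perp\nu$. Put
\[
W:=\{|y'|<M,\ |y_\nu|<1\},\qquad g:=\frac18+C_1\frac{|y'|^2}{M^2}+\frac{9-(y_\nu+2)^2}{80},\qquad V^\pm:=U\pm sg .
\]
Choose $M$, independently of $K$, so that $g$ has Laplacian at most $-1/80$ in the variable $y$. Then $V^\pm$ are barriers, with $r=2(M+1)Ks$.

On $W$ we have $\partial g/\partial y_\nu\le-1/40$. Since $s=o(R)$, we also have $\partial U=\nu+o(1)$ and $|\Delta U|+\lambda u=o(1/s)$ there. For large $K$, it follows that on $W$
\[
|\partial V^+|^2\le1,\qquad \lambda u+\Delta V^+\le-c_K/s,\qquad |\partial V^-|^2\ge1+c/K,\qquad \Delta V^-\ge c_K/s .
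\]

Next we check that $V^-\le u\le(V^+)_++\iota$ on $\partial W$. Where $y_\nu\ge1$, this follows from $|u-U|\le s/20$. Where $y_\nu\le-1$, it follows from $V^-<0$ and $u\le\iota$. Where $|y'|\ge M$, it follows from $g\ge C_1$ and~\eqref{eq:trap}.

Both parts of Lemma~\ref{lem:barrier} therefore apply, and they give
\[
\sum_W\big(u-(V^+)_+-\iota-t\big)_++\sum_W(V^--u)_+\le C_Ks^d(t+s^2/R)=o(s^{d+1}).
\]
The ball $B(x;s)$ lies in $W$, and $\log N=o(s)$. By~\eqref{eq:lip}, both summands must then be $o(s)$ at $x$. Since $g<1/4$ at $x$, we conclude that $|u(x)-\bar U(x)|\le s/4+o(s)$. \qed

\section{Shifting Columns of Obstacles}\label{S:shift}

For a function $\psi$ on $\partial\sB$, define
\[
\psi^\sharp(x):=\Big(\frac R{|x|}\Big)^{d-1}\psi\Big(\frac{Rx}{|x|}\Big),\qquad \Fi(\psi):=\sum_{x\in\Li}\sigma(x)\psi^\sharp(x)-\int_{\partial\sB}\psi\,dS .
\]
The linear functional $\Fi$ compares the flux with surface measure. The extension $\psi^\sharp$ satisfies the Robin condition
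\begin{equation}\label{eq:robin}
\partial_n\Psi+\frac{d-1}R\Psi=0\quad\text{on }\partial\sB,
\end{equation}
where $n$ is the outward normal. The key estimate is the following. We apply it to the polynomial family of functions constructed in Subsection~\ref{SS:int}, and the corresponding moves are included in (G3).

\begin{lemma}[Equidistribution of the flux]\label{lem:equi}
Let $x_0\in\partial\sB$ and $Ks\le r\le\delta R/20$. If $\psi$ is supported in $B(x_0;r)$ and $|\partial^k\psi|\le Cr^{-k}$ for $k\le4$, then
\[
|\Fi(\psi)|\le C\,\Xi,\qquad\text{where }\Xi:=r^{d-2}(t+s^2/r).
\]
\end{lemma}

We prove this in the next two subsections. By lattice symmetry, we may assume that $x_0\cdot e_1\ge R/\sqrt d$. Taking $\delta$ small, we then have $x_1\ge|x|/(2\sqrt d)$ on $B(x_0;5r)$. Write $x=(x_1,x')$, and put
\[
\eta^\flat(x'):=\frac{\psi}{\partial_1U}\Big(\sqrt{R^2-|x'|^2},\,x'\Big),\qquad \eta(x):=\eta^\flat(x')\,\chi\Big(\frac{(x-x_0)\cdot e_1}r\Big).
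\]
Here $0\le\chi\le1$ is a fixed smooth function, equal to one on $[-2,2]$ and supported in $[-3,3]$. Then $\eta$ is supported in $B(x_0;4r)$ and $|\partial^k\eta|\le Cr^{-k}$ for $k\le4$. Moreover, $\eta=\eta^\flat$ on $\Li\cap\{x_1>0\}$. Finally, let
\[
Df(x):=\tfrac12\big(f(x+e_1)-f(x-e_1)\big).
\]

\subsection{Balance of Forces}

\begin{lemma}\label{lem:force}
We have
\[
\Big|2\ip{\eta\sigma}{Du}+\sum_{x'\in\Z^{d-1}}\eta^\flat(x')\Big|\le Cr^{d-2}\log N .
\]
\end{lemma}

\pf{Lemma~\ref{lem:force}}
The proof uses only the Lipschitz bound on $\eta$. Treating positive and negative parts separately, we may assume that $0\le\eta^\flat\le1$.

\smallskip\noindent\textbf{The move.}
Fix $\theta\in(0,1)$ and $e=\pm e_1$. For each $x'$ with $\eta^\flat(x')>\theta$, the sites of $\Li\cap\{x_1>0\}$ above $x'$ form a segment $\{y,y+e,\dots,y+je\}$. Let $k_\theta\le Cr^{d-1}$ be the number of these segments. The map $T$ gives each site $x\ne y$ of a segment the old state of $x-e$. It makes $y$ open if $e=e_1$, and closed if $e=-e_1$.

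If $e=e_1$, then $T\Oi$ has the law $\P$ conditioned on $k_\theta$ given sites being open. So $T$ is a move with $m=-k_\theta$ and no restriction on $\Oi$.

If $e=-e_1$, let $E$ be the event that the inner ends of all the segments are open. It occurs by Lemma~\ref{lem:layer}. It has probability $p^{k_\theta}$ and is independent of $T\Oi$. Also $\E[\Wi(T\Oi)]\le\E[\Wi]$, by monotonicity. So $T$ is a move with $m=k_\theta$.

As $\theta$ varies, only $O(r^{d-1})$ different moves arise.

\smallskip\noindent\textbf{The test function.}
Let $\tau f:=f(\cdot-e)$ and $q:=\tau u-u$. Put
\[
\eta_\theta:=\min\Big\{1,\frac{r(\eta-\theta)_+}{\sd-1}\Big\}\ \text{ where }\sd>1,\qquad \eta_\theta:=1_{\{\eta>\theta\}}\ \text{ where }\sd\le1,
\]
and let $v_\theta:=u+\eta_\theta q$. Thus we pass from $u$ to $\tau u$ sharply next to the obstacles, and more gradually away from them.

The function $v_\theta$ vanishes on $T\Oi\cap B(0;R+C_0s+1)$, and it is at most $\iota$ outside that ball. By Lemma~\ref{lem:energy}, $\sum|v_\theta-u|\le Cr^d$, so that $\|v_\theta\|^2/\|u\|^2=1+O(1/R)$. Hence~\eqref{eq:switch} gives, for $e=\pm e_1$,
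\begin{equation}\label{eq:shiftlow}
Q(v_\theta)\ge\mp k_\theta-Cr^{d-2}\log N .
\end{equation}

\smallskip\noindent\textbf{The energy.}
We have $Lq=\tau\sigma-\sigma$, and $\eta_\theta=1_{\{\eta>\theta\}}$ on the supports of $\sigma$ and $\tau\sigma$. Using~\eqref{eq:IMS} and $\sigma u=0$, we obtain the exact formula
\begin{equation}\label{eq:shiftQ}
Q(v_\theta)=\ip{1_{\{\eta>\theta\}}}{u\,\tau\sigma-\sigma\,\tau u}+\sum_{{\rm edges}\ \{x,y\}}q(x)q(y)(\eta_\theta(x)-\eta_\theta(y))^2 .
\end{equation}

We now integrate over $\theta\in(0,1)$. The first term becomes
\[
\sum_x\sigma(x)\big[\eta(x+e)u(x+e)-\eta(x)u(x-e)\big]=\pm2\ip{\eta\sigma}{Du}+O(1),
\]
because $\eta$ is constant along the segments.

Along an edge $\{x,y\}$, both $r\eta$ and $\sd$ change by $O(1)$. So $|\eta_\theta(x)-\eta_\theta(y)|\le C/(1+\sd(x))$, and this difference vanishes unless $\theta$ lies in an interval of length $C(1+\sd(x))/r$. The second term of~\eqref{eq:shiftQ} therefore integrates to at most
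\[
\frac Cr\sum_{B(x_0;5r)}\frac{|\nabla u|^2}{1+\sd}\le Cr^{d-2}\log N,
\]
by Lemma~\ref{lem:energy}. Since $\int_0^1k_\theta\,d\theta=\sum\eta^\flat$, the two signs in~\eqref{eq:shiftlow} give the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:equi}}

The force in Lemma~\ref{lem:force} is quadratic in $u$, and we linearize it around $U$. Put
\[
\phi:=\partial_1U\,(\partial U\cdot\partial\eta),\qquad \Psi_0:=\eta\,\partial_1U-\phi U .
\]
On $\partial\sB$ we have $U=0$, $\partial U=-n$ and $\partial_n\partial_1U=-(d-1)R^{-1}\partial_1U$. It follows that $\Psi_0=\psi$ there and that $\Psi_0$ satisfies~\eqref{eq:robin}. Hence $|\Psi_0-\psi^\sharp|\le Cs^2/r^2$ on $\Li$, and~\eqref{eq:flux} gives
\begin{equation}\label{eq:Psi0}
\Fi(\psi)=\ip\sigma{\Psi_0}-\int_{\partial\sB}\psi\,dS+O(\Xi).
\end{equation}

Consider the symmetric bilinear form
\[
\Bi(f,g):=\ip{Lf}{\eta Dg-\phi g}+\ip{Lg}{\eta Df-\phi f}.
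\]
We have $\sum\eta^\flat=\int_{\partial\sB}\eta n_1\,dS+O(r^{d-2})$, and $\eta n_1=-\psi$ on $\partial\sB$. Since $\sigma u=0$, Lemma~\ref{lem:force} says that
\begin{equation}\label{eq:Buu}
\Bi(u,u)=\int_{\partial\sB}\psi\,dS+O(\Xi).
\end{equation}
Next, $LU=O(R^{-2})$ and $DU=\partial_1U+O(R^{-2})$. With~\eqref{eq:flux} and Lemma~\ref{lem:energy}, this gives
\begin{equation}\label{eq:BuU}
\Bi(u,U)=\ip\sigma{\Psi_0}+O(r^{d-2}).
\end{equation}

\medskip\noindent\textbf{A local density for $\Bi$.}
Write $\nabla_if:=f(\cdot+e_i)-f$, $\mathsf m_if:=\frac12(f+f(\cdot+e_i))$ and $f^*:=f(\cdot+e_1)$. We sum by parts, using the rules
\[
\nabla_i(fg)=\mathsf m_if\,\nabla_ig+\nabla_if\,\mathsf m_ig,\qquad 2\ip{af}{Df}=-\ip{\nabla_1a}{ff^*}.
\]
This gives $\Bi(f,g)=\sum_x\Ti_x(f,g)$, where $\Ti_x$ is the symmetric bilinear form with
\begin{align*}
\Ti_x(f,f)={}&\sum_{i=1}^d\Big[(\nabla_1\mathsf m_i\eta)\,\nabla_if\,\nabla_if^*-2\nabla_i\eta\,\nabla_if\,\mathsf m_iDf+2\nabla_if\,\nabla_i(\phi f)\Big](x)\\
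&-\lambda\big[(\nabla_1\eta)ff^*+2\phi f^2\big](x).
\end{align*}
It vanishes for $x\notin B(x_0;5r)$, so all sums below are over this ball. It also satisfies
\begin{equation}\label{eq:Tbound}
|\Ti_x(f,g)|\le\frac Cr\Big(|\nabla f|+\frac{|f|}r\Big)(x)\,\Big(|\nabla g|+\frac{|g|}r\Big)(x).
\end{equation}

By Taylor's formula, $\Ti_x(U,U)=\Theta(x)+O(r^{-2})$, where
\begin{align*}
\Theta&:=(|\partial U|^2-\lambda_RU^2)(\partial_1\eta+2\phi)-2\phi+2U\,\partial U\cdot\partial\phi\\
&\phantom{:}=\operatorname{div}\big[(|\partial U|^2-\lambda_RU^2)\eta e_1-2\eta\,\partial_1U\,\partial U+2\phi U\partial U\big].
\end{align*}
On $\partial\sB$, the normal component of this vector field is $-\eta n_1=\psi$. Therefore
\begin{equation}\label{eq:BUU}
\sum_{x\in\sB}\Ti_x(U,U)=\int_{\partial\sB}\psi\,dS+O(r^{d-2}).
\end{equation}
On $\Li$ we have $\partial_1\eta=0$, $U=O(s)$ and $|\partial U|^2=1+O(s/R)$. The terms $2\phi|\partial U|^2$ and $-2\phi$ in $\Theta$ then nearly cancel, which is the reason for our choice of $\phi$. We get
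\begin{equation}\label{eq:Tlayer}
\Ti_x(U,U)=O(s/r^2)\qquad\text{for }x\in\Li .
\end{equation}

\medskip\noindent\textbf{The remainder.}
Let $X:=\{u>3t\}$. By bilinearity,
\begin{align*}
\Bi(u,u)-2\Bi(u,U)+\sum_{\sB}\Ti_x(U,U)={}&\sum_X\Ti_x(u-U,u-U)+\sum_{X^c}\Ti_x(u,u)\\
&+\sum(1_\sB-1_X)\Ti_x(U,U)-2\sum_{X^c}\Ti_x(u,U).
\end{align*}
By~\eqref{eq:Buu}, \eqref{eq:BuU} and~\eqref{eq:BUU}, the left side equals $2\int_{\partial\sB}\psi\,dS-2\ip\sigma{\Psi_0}+O(\Xi)$. In view of~\eqref{eq:Psi0}, it remains to show that each of the four sums on the right is $O(\Xi)$.

For the first sum, use~\eqref{eq:Tbound}, Lemma~\ref{lem:cacc} with radius $15r$, and $|u-U|\le Cs$ on $X$. For the second, use~\eqref{eq:Tbound} and Lemma~\ref{lem:energy}. In the third, only the $O(sr^{d-1})$ sites of $\Li$ contribute, and~\eqref{eq:Tlayer} applies.

For the fourth sum, let $u_1:=u\wedge4t$. Then $u=u_1$ on $B(x;3)$ for $x\in X^c$, so
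\[
\sum_{X^c}\Ti_x(u,U)=\Bi(u_1,U)-\sum_X\Ti_x(u_1,U).
\]
Since $L(\eta DU-\phi U)=O(r^{-2})$, we have
\[
\Bi(u_1,U)=\ip{u_1}{L(\eta DU-\phi U)}+O(r^{d-2})=O(tr^{d-2}).
\]
By~\eqref{eq:Tbound}, $\sum_X|\Ti_x(u_1,U)|\le Cr^{-1}\sum_X|\nabla u_1|+Ctr^{d-2}$. Now $|\nabla u_1|$ vanishes unless $u\le5t$. Moreover $|\nabla U|\ge c$, so that
\[
|\nabla u_1|\le C|\nabla u|\,|\nabla U|\le C|\nabla u|^2+C|\nabla(u-U)|^2 .
\]
Lemmas~\ref{lem:energy} and~\ref{lem:cacc} thus give $\sum_X|\nabla u_1|\le Cr\,\Xi$, which completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:int}}\label{SS:int}

We test the equation $Lu=\sigma$ against the Green function of the linearized problem.

\medskip\noindent\textbf{The linearized problem.}
Consider $L_c:=\Delta_c+\lambda_R$ in $\sB$ with the boundary condition~\eqref{eq:robin}. This operator is self-adjoint and has compact resolvent. Its kernel is spanned by $\partial_1U,\dots,\partial_dU$, a non-degeneracy property familiar from~\cite{BDV}.

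To see this, expand in spherical harmonics. In degree zero, the only regular solution is $U$, which violates~\eqref{eq:robin}. In degree one, the solutions $\partial_iU$ satisfy~\eqref{eq:robin}, and their radial factor does not change sign. So $\lambda_R$ is the lowest eigenvalue of $-\Delta_c$ in degree one. In higher degrees the lowest eigenvalue is strictly larger.

Let $G(x,y)$ be the integral kernel of the inverse of $L_c$ on the orthogonal complement of these functions. We use the classical estimates
\begin{equation}\label{eq:green}
|\partial_x^kG(x,y)|\le C_k|x-y|^{2-d-k}\quad(k\ge1),\qquad |G(x,y)|\le CR^{1/2}|x-y|^{3/2-d}.
\end{equation}
The second is weakened so as to cover the logarithm in $d=2$. By scaling, the constants do not depend on $R$. For the invertible operator $\Delta_c$ with condition~\eqref{eq:robin}, these bounds are contained in~\cite{K}. They pass to $G$ by iterating the resolvent identity when $k\le1$, and by local Schauder estimates when $k\ge2$.

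\medskip\noindent\textbf{The test function.}
Fix a site $y$ of depth $h:=R-|y|\ge Ks$. Let $g$ be a fixed smooth probability density, rescaled so that it is supported in $B(y;h/K)$. Put $\mathbf a:=2\int g\,\partial U\big/\int_\sB U^2$, so that $|\mathbf a|\le CR^{-d-2}$. Then $g+(\mathbf a\cdot x)U$ is orthogonal on $\sB$ to each $\partial_iU$. Applying $G$, we obtain $\Psi$ satisfying~\eqref{eq:robin} and
\[
L_c\Psi=g+(\mathbf a\cdot x)U\quad\text{in }\sB .
\]
Let $\psi$ be the restriction of $\Psi$ to $\partial\sB$.

Extend $\Psi$ to $\Li\setminus\sB$ by its Taylor polynomial of order four in the radial variable, and by zero further out. Put $\ell(x):=|x-y|+h/K$. By~\eqref{eq:green} and interior estimates near $y$, on $\sB\cup\Li$ we have
\begin{equation}\label{eq:Psi}
|\partial^k\Psi|\le C\ell^{2-d-k}\quad(1\le k\le4),\qquad |\Psi|\le CR^{1/2}\ell^{3/2-d}.
\end{equation}
Note that $\ell\ge h/2$ on $\Li$. We claim that
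\begin{equation}\label{eq:rep}
(u-U)(y)=\Fi(\psi)+O(s/K+s^2/R).
\end{equation}

First, $\Psi$ and $\psi^\sharp$ agree to first order on $\partial\sB$, so $|\Psi-\psi^\sharp|\le Cs^2\ell^{-d}$ on $\Li$. Summing over dyadic ranges of $\ell$ with~\eqref{eq:flux}, we get
\[
\sum_{\Li}\sigma\,|\Psi-\psi^\sharp|\le Cs^2/h\le Cs/K .
\]
Green's formula gives $\int_{\partial\sB}\psi\,dS=\int_\sB U\,L_c\Psi=\int Ug$, because $\int_\sB xU^2=0$. Hence
\[
\Fi(\psi)=\ip u{L\Psi}-\int Ug+O(s/K).
\]

Second, we evaluate $\ip u{L\Psi}$. Sites with $|x|\ge R+C_0s$ are negligible. At the other sites,
\[
|L\Psi-L_c\Psi|\le C\ell^{-2-d}+CR^{-3}|\Psi|,\qquad u\le C\min\{K\ell,R\}.
\]
So replacing $L$ by $L_c$ costs $O(K^2/h+1)=O(1)$. The function $L_c\Psi$ vanishes on $\partial\sB$, and is therefore $O(s\ell^{-1-d})$ on $\Li\setminus\sB$. There $u\le s$, so this region contributes $O(s^3/h^2)=O(s/K)$. Thus
\[
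\ip u{L\Psi}=\ip ug+\mathbf a\cdot\sum_xx\,u\bar U+O(s/K).
\]
Write $2u\bar U=u^2+\bar U^2-(u-\bar U)^2$. By the choice of the center, $|\sum xu^2|\le CR^{d+2}$. By symmetry, $\sum x\bar U^2=0$. Also $\sum|x|(u-\bar U)^2\le Cs^2R^{d+1}$. So the term with $\mathbf a$ is $O(1+s^2/R)$.

Third, the midpoint rule gives $\ip Ug=\int Ug+O(K^2/h)$ and $\sum g=1+O(K/h)$. The ball $B(y;h/2)$ contains no obstacle, and on it $|u-U|\le s$ and $\Delta(u-U)=O(s/R^2)$. By the gradient estimate, $|\nabla(u-U)|\le Cs/h$ on the support of $g$. Therefore
\[
\ip ug-\int Ug=(u-U)(y)+O(s/K),
\]
and~\eqref{eq:rep} follows.

\medskip\noindent\textbf{Summing over scales.}
Suppose first that $h\le\delta R/20$. Let $y^*:=Ry/|y|$, and let $r_k:=2^kh$ for $0\le k\le j$, where $j$ is maximal with $r_j\le\delta R/20$. Let $\zeta_k$ be a cutoff equal to one on $B(y^*;r_k/4)$ and supported in $B(y^*;r_k/2)$. Let $b_k$ be the value of $\psi$ at a point at distance $r_k$ from $y^*$. Define
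\[
\psi_0:=\zeta_0(\psi-b_0),\qquad \psi_k:=\zeta_k(\psi-b_k)-\zeta_{k-1}(\psi-b_{k-1})\quad(1\le k\le j).
\]
Any two points of $\partial\sB$ at distance of order $r_k$ from $y^*$ can be joined in $\overline{\sB}$ by a path of length $O(r_k)$ on which $\ell\ge cr_k$. By~\eqref{eq:Psi}, the values of $\psi$ at these points differ by $O(r_k^{2-d})$. It follows that $r_k^{d-2}\psi_k$ satisfies the hypotheses of Lemma~\ref{lem:equi} at scale $r_k$.

The remainder $\psi-\sum_k\psi_k=(1-\zeta_j)\psi+\zeta_jb_j$ has derivatives of order $i$ bounded by $CR^{2-d-i}$, for $0\le i\le4$. A partition of unity splits it into boundedly many pieces at scale $\delta R/20$. If $h>\delta R/20$, we split $\psi$ itself in this way.

In both cases, Lemma~\ref{lem:equi} gives
\[
|\Fi(\psi)|\le Ct\log N+Cs^2/h\le Cs/K,
\]
since $\log N\le t/K$ and $h\ge Ks$. By~\eqref{eq:rep} and $s=o(R)$, we obtain $|(u-U)(y)|\le Cs/K+o(s)$. This is at most $s/20$ when $K$ is large. \qed

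\section{Proof of the Main Theorems}\label{S:main}

We return to the original coordinates. The following consequence of~\eqref{eq:ZW} is used twice. If an event $F$, which may involve both the walk and the obstacles, satisfies $\bP(F,\tau_\Oi>N)\le\gamma\Wi$ for every $\Oi\in\Gi$, then
\begin{equation}\label{eq:transfer}
\mu_N(F\cap\Gi)\le\gamma|\Lambda| .
\end{equation}

\subsection{Proof of Theorem~\ref{th:upper}}

Put $\ell_N:=C(\log N)^2$ with $C$ large. By Theorem~\ref{th:u}, with probability tending to one, $B(z;\varrho-\ell_N)$ contains no obstacle and $u\le\iota$ outside $B(z;\varrho+\ell_N)$.

\medskip\noindent\textbf{Confinement.}
If $u(x)\ge1$ and $u(y)\le\iota$, then
\[
P^n(x,y)=P^n(y,x)\le\kappa^nu(y)/u(x)\le\kappa^n\iota .
\]
Let $F$ be the event that the walk visits both $\{u\ge1\}$ and $\{u\le\iota\}$ by time $N$. Sum over the times of the two visits, and use $\|P\|=\kappa$ before and after them. This gives
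\[
\bP(F,\tau_\Oi>N)\le CN^2|\Lambda|^{3/2}\iota\,\Wi .
\]
By~\eqref{eq:transfer}, $\mu_N(F)\to0$. With probability tending to one, the walk visits $x_N$ by Theorem~\ref{th:A}, and $u(x_N)\ge1$ by Lemma~\ref{lem:first}. Hence $\rng\subset B(z;\varrho+\ell_N)$ with probability tending to one.

\medskip\noindent\textbf{Covering.}
Let $z'$ be the center of the smallest closed ball containing $\rng$. It depends only on the path.

With probability tending to one, every ball $B(x;\log N)$ with $x\in\Lambda$ that misses the range contains an obstacle. Then every point of $B(z;\varrho-2\ell_N)$ is within $2\log N$ of the range. Together with confinement, this gives $|z-z'|\le4\ell_N$. So the event
\[
F':=\{B(z';\varrho-5\ell_N)\cap\Oi\ne\emptyset\}
\]
has probability tending to zero.

If the path misses a site of $B(z';\varrho-5\ell_N)$, then $F'$ has conditional probability at least $1-p$ given the path. The probability of missing such a site is therefore at most $\mu_N(F')/(1-p)$, which tends to zero. Thus $B(z;\varrho-9\ell_N)\subset\rng$ with probability tending to one. \qed

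\subsection{Proof of Theorem~\ref{th:lower}}

Let $k:=\lceil c\log N\rceil$ and $m:=10k$. Let $\mathcal P$ be the set of $N$-step paths whose range lies between $B(y;a)$ and $B(y;a+k)$ for some $y$ and some $a\ge\varrho/2$. By Theorem~\ref{th:A}, it suffices to show that $\mu_N(\mathcal P)\to0$.

Fix such a pair $(y,a)$ for each path in $\mathcal P$. At least $c'\varrho^{d-1}$ lattice lines parallel to $e_1$ pass within $a/2$ of $y$. Choose one, and let $x$ be the point of the range on it with the largest first coordinate. At the first visit to $x$, insert the straight excursion from $x$ to $x+me_1$ and back. The new path has $N+2m$ steps and visits $m$ new sites.

We claim that the new path determines both the old path and the line. We have $|x-y|\ge a-1$ and $(x-y)\cdot e_1\ge0.8|x-y|$. So the tip $x+me_1$ is at distance at least $7k-1$ from the old range. Hence all points of the new range within distance $2k$ of the tip lie on a single line parallel to $e_1$. No point of the old range has this property, since each is within $k$ of $B(y;a)$. This identifies the line, and then the tip. The tip is visited only once, which identifies the excursion.

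Summing the weights of the new paths, we obtain
\[
c'\varrho^{d-1}\Big(\frac p{4d^2}\Big)^m\mu_N(\mathcal P)\,Z_N\le Z_{N+2m}\le Z_N .
\]
If $c$ is small, then $\mu_N(\mathcal P)\le\varrho^{-1/2}$ for large $N$. \qed

\subsection{Proof of Theorem~\ref{th:boundary}}

Every lattice line that meets the range contains a point of $\partial\rng$. So the lower bound follows from Theorem~\ref{th:A}.

Given the path, $|\Oi\cap\partial\rng|$ is binomial with parameters $|\partial\rng|$ and $1-p$. Let $Y$ be the set of open sites adjacent to an obstacle. Then, with probability tending to one,
\[
|\partial\rng|\le C|\Oi\cap\partial\rng|\le C|Y\cap\rng| .
\]
Let $\Oi\in\Gi$, and split $Y$ into $Y_1:=Y\cap\{u\ge1\}$ and $Y_0:=Y\setminus Y_1$. The first part is controlled by the total flux:
\[
|Y_1|\le\sum_Yu\le\sum\sigma=\lambda\sum u\le C\varrho^{d-1}.
\]
It remains to bound the number of visits to $Y_0$. We do so with a supermartingale of Donsker--Varadhan type.

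Let $\xi\colon\R\to[0,1]$ be smooth and supported in $[-2,2]$, with $\xi(a)=1-a^2$ for $|a|\le1/2$. For a small constant $\delta'>0$, put
\[
\varphi(x):=1+\xi\Big(\frac{|x-z|-R}{\delta'R}\Big).
\]
Where $\big||x-z|-R\big|\le\delta'R/2$, we have
\[
L\varphi\le-2(\delta'R)^{-2}+C(\delta')^{-1}R^{-2}\le0 .
\]
Further inside, Lemma~\ref{lem:first} gives $u\ge cR$, and so $L\varphi\le CR^{-2}\le CR^{-3}u$.

Let $\Omega$ be the set of open sites in $B(z;R+\delta'R/2)$, and let $H:=(u+\varphi)1_\Omega$. Since $\varphi\ge1$, on $\Omega$ we have
\[
PH\le(\kappa+CR^{-3})H-\frac1{2d}1_Y .
\]
On $Y_0$ we have $H\le3$. So there is $\alpha=\alpha(d)>0$ such that $e^{\alpha1_{Y_0}}PH\le(\kappa+CR^{-3})H$ on $\Omega$. Iterate this inequality $N$ times, and use $1\le H\le CR$ on $\Omega$ and $NR^{-3}\le C\varrho^{d-1}$. We get
\[
\bE\Big[\exp\Big\{\alpha\sum_{n<N}1_{Y_0}(S_n)\Big\}1_{\{\rng\subset\Omega\}}\Big]\le CR\,e^{C\varrho^{d-1}}\,\Wi .
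\]
By Theorem~\ref{th:A} and Lemma~\ref{lem:first}, $\mu_N(\rng\subset\Omega)\to1$. Markov's inequality and~\eqref{eq:transfer} now show that, for $C'$ large, the walk makes at most $C'\varrho^{d-1}$ visits to $Y_0$ with probability tending to one. Hence $|Y\cap\rng|\le C\varrho^{d-1}$ with probability tending to one. \qed

\appendix
\section{Index of notation}\label{app}

\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$\mu_N$, $Z_N$, $\varrho_N$, $\beta$, $\lambda_*$ & Section 1 & $K$, $s$, $t$ & Subsection 2.3\\
$\lambda$, $u$, $\kappa$, $\Wi$, $L$, $\sigma$, $Q$ & Subsection 2.1 & $\sd$ & Subsection 3.1\\
$R$, $z$, $\sB$, $U$, $\bar U$, $\iota$ & Subsection 2.1 & window, $|\nabla f|$, $\Li$ & Subsection 3.2\\
move, $\Gi$ & Subsection 2.2 & $\psi^\sharp$, $\Fi$, $\Xi$, $\eta$, $D$ & Section 5
\end{tabular}
\end{center}

\end{document}
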